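\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\BPS}{\mathcal{BPS}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\pH}{{}^p\mathcal{H}}
\newcommand{\pD}{{}^pD}
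\newcommand{\git}{/\!/}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\centerline{\Large\bf Semistable Sheaves on Arbitrary Surfaces}
\centerline{\Large\bf and the Oscillator Algebra}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Introduction}

Throughout, $S$ is a smooth connected complex projective surface with canonical bundle $K$, and homology has rational coefficients. The oscillator algebra of $S$ has generators $p_i^\alpha$, for $i\ne0$ and $\alpha\in H^*(S)$, with supercommutators $[p_i^\alpha,p_j^\beta]=i\,\delta_{i+j,0}\langle\alpha,\beta\rangle$. Its Fock module has character
$$
Z_S(q,t)=\prod_{l\ge1}\frac{(1+t^{-1}q^l)^{b_1(S)}(1+tq^l)^{b_3(S)}}{(1-t^{-2}q^l)(1-q^l)^{b_2(S)}(1-t^2q^l)}.
$$
This is also G\"ottsche's generating function for the Hilbert schemes of points of $S$ [G\"o]. Nakajima and Grojnowski explained the coincidence by an action on the cohomology of these schemes [Na], [Gr].

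Following a prediction of Vafa and Witten [VW], Baranovsky [Ba] extended the action to the Gieseker moduli spaces $M^G(r,n)$ of sheaves of rank $r$, determinant $L$ and $c_2=n$. He also identified the vacuum vectors with the intersection cohomology of the Uhlenbeck spaces $M^U(r,n)$. His theorem makes two assumptions on the polarization $H$:

\smallskip
(a) $r$ and $c_1(L)\cdot H$ are coprime; \qquad (b) $K$ is trivial or $K\cdot H<0$.
\smallskip

Larger algebras have since been made to act on moduli of stable sheaves, see [Ne2], [Ne3], [Pf]; the question of removing (a) is raised in [Ne2]. Mellit, Minets, Schiffmann and Vasserot [MMSV] treat arbitrary surfaces and stacks closed under modification at points. They prove the relations between creation and annihilation operators on tautological classes, and conjecture them on all of the homology. Without (a) there is a further difficulty: modifying a Gieseker semistable sheaf at a point can make it unstable, so the usual correspondences leave the moduli spaces. For one-dimensional sheaves on symplectic surfaces this was overcome by Davison, Hennecart, Kinjo, Schiffmann and Vasserot [DHKSV], who embed BPS cohomology in the homology of a larger stack.

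\bigskip

In this paper we remove both (a) and (b). The algebra will act on the BPS cohomology of the Vafa--Witten moduli spaces of Gieseker semistable Higgs sheaves. This is $H^*(M^G(r,n))$ under (a) and (b), and it is $IH^*(M^G(r,n))$ whenever $K\cdot H<0$. Our only hypothesis is the Symmetry Condition of Section 1. For every $S$, $r$ and $L$ it is satisfied by a generic real polarization. It also holds whenever (a) does, and for all polarizations on $\mathbb{P}^2$, K3 and abelian surfaces. We prove the following.

\smallskip
(1) The oscillator algebra acts, with the same commutation relations as in [Ba], for every surface, rank and determinant (Theorem 4.1).

(2) If $K\cdot H<0$, the vacuum space is again $\bigoplus_n IH^*(M^U(r,n))$, whether or not the rank and degree are coprime (Theorem 3.2 and Corollary 4.2).

(3) The condition on $H$ cannot be dropped. There is a polarized ruled surface with $K\cdot H<0$ for which $\bigoplus_nIH^*(M^G(2,n))$ has no oscillator action at all compatible with the grading by $n$ (Theorem 4.3).
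\smallskip

\noindent For $K\cdot H\ge0$ we do not give a geometric description of the vacuum space.

\bigskip

As in [DHKSV], we pass to a larger stack, here that of $\mu$-semistable Higgs sheaves. We map it to an Uhlenbeck space and show that BPS cohomology is the lowest step of the resulting perverse filtration. Over the Uhlenbeck spaces the correspondences have fibres of dimensions $0$ and $2$, and this forces them to preserve the filtration. The relations themselves are proved in the Borel--Moore homology of a stack of torsion-free sheaves, of which BPS cohomology is a subquotient.

\tableofcontents

\section{Moduli spaces and BPS cohomology.}

Fix $r\ge1$, a line bundle $L$ and an ample class $H\in NS(S)_{\mathbb R}$, and put $\mu=c_1(L)\cdot H/r$. A {\it Higgs sheaf} is a torsion-free sheaf $F$ with a map $\Phi:F\to F\otimes K$. Equivalently, it is a pure two-dimensional sheaf with compact support on the total space $X$ of $K$. It is $\mu$-semistable if no $\Phi$-invariant subsheaf has larger slope. It is Gieseker semistable if, in addition, no invariant subsheaf of equal slope has larger $\chi/\rk$.

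Let $\fN_n^{ss}\subset\fN_n^\mu$ be the stacks of Gieseker semistable and $\mu$-semistable Higgs sheaves with rank $r$, $c_1=c_1(L)$ and $c_2=n$. Let $g:\fN_n^{ss}\to N_n$ be the good moduli space (cf. [TT]). A superscript $\circ$ denotes the open part where $F$ itself is $\mu$-semistable. A subscript $L$ on homology or cohomology denotes supports in the closed locus $\det F\simeq L$.

\bigskip

{\bf Symmetry Condition.} If $\xi=rc'-r'c_1(L)$, with $c'\in NS(S)$ and $0<r'<r$, satisfies $\xi\cdot H=0$, then $\xi\cdot K=0$.

\bigskip

We assume this everywhere except in Theorem 4.3.

\medskip

{\bf Examples.} The condition holds for all $H$ outside a countable union of hyperplanes. It is vacuous under (a). It also holds if $K$ is numerically a multiple of $H$, possibly zero, and hence on all surfaces of Picard number one.

\medskip

We use the condition only through the following consequence of Riemann--Roch. If $F_1,F_2$ are subquotients of slope $\mu$ of members of the stacks $\fN_n^\mu$, then
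\begin{equation}\label{sym}
\chi(F_1,F_2)=\chi(F_2,F_1).
\end{equation}

Consecutive slopes in the ordinary Harder--Narasimhan filtration of a $\mu$-semistable Higgs sheaf differ by at most $K\cdot H$. The Bogomolov inequality for the factors and the Hodge index theorem then show, as in [HL, 4.C], that $\fN_n^\mu$ is empty for $n\ll0$ and that the walls for $n\le n_1$ are locally finite in the ample cone. Each assertion below can be checked on finitely many $n$ at a time. So in the proofs we replace $H$ by a nearby rational class on the same walls, and then by an integral multiple. In the range $n\le n_1$ this changes neither the stacks nor (\ref{sym}).

\bigskip

We need three results from cohomological Donaldson--Thomas theory. Write $\D$ for the dualizing complex and $\phi_W=(\Gamma_{\{\re W\le0\}}-)|_{W=0}$ for vanishing cycles.

\medskip

(A) {\it Dimensional reduction} [Ki1]. Let $\fB$ be a quasi-smooth derived Artin stack of virtual dimension $d$, and $\pi:\widetilde\fB\to\fB$ its $(-1)$-shifted cotangent stack. The fibres of $\pi$ are dual to the obstruction spaces. The canonical orientation of $\widetilde\fB$ defines a perverse sheaf $\varphi$ [BBBJ]. For $\psi_\fB=\varphi[d]$ one has
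$$\pi_*\psi_\fB\simeq\D_\fB.$$
The complex $\psi$ is compatible with $!$-pullback along smooth maps and, by the Thom--Sebastiani theorem, with products. If $B$ is the derived zero locus of a section $s$ of a vector bundle $E$ on a smooth variety $Y$, then $\psi_B=\phi_W\pi^*\D_Y$ for the function $W=\langle s,\cdot\rangle$ on $E^\vee$. In this case the isomorphism is induced by the inclusion of supports $\pi^{-1}(B)\subset\{\re W\le0\}$.

For a stack of torsion-free sheaves on $S$, the stack $\widetilde\fB$ parametrizes Higgs sheaves. So $\varphi$ is defined on $\fN_n^\mu$.

\medskip

(B) {\it The integral isomorphism} [KPS, Theorem B]. Let $\fU$ be a quasi-separated oriented $(-1)$-shifted symplectic stack with affine stabilizers. Let $gr:Filt(\fU)\to Grad(\fU)$ and $ev:Filt(\fU)\to\fU$ be the maps from its stack of filtered points. Then $gr_*ev^!\varphi$ is, on each component, a shift of the perverse sheaf $\varphi$ of $Grad(\fU)$.

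\medskip

(C) {\it Cohomological integrality} [BDIKP]. By (\ref{sym}) the quotient stack $\fN_n^{ss}$ is orthogonal in the sense of {\it loc.\ cit.} Hence $g_*\varphi$ is a direct sum of shifted perverse sheaves. One sets $\BPS_n=\pH^1(g_*\varphi)$. If the stack is smooth and $\varphi$ is the shifted constant sheaf, $\BPS_n$ is the intersection complex of the closure of the stable locus.

\bigskip

{\bf Definition.} The BPS cohomology with determinant $L$ is the graded space
$$V^i(n)=H_L^{\,i+1-\chi(\Oo_S)}(N_n,\BPS_n).$$
Replacing $N_n$ by $N_n^\circ$ defines $V^\circ(n)$.

\medskip

{\bf Examples.} Let $M^G(r,n)$ be the closure of the stable locus in the Gieseker moduli space of sheaves with determinant $L$.

(i) If $K\cdot H<0$, every semistable Higgs sheaf has $\Phi=0$, and $\fN_n^\mu$ is smooth. The determinant map becomes a product after an isogeny of $Pic^0(S)$. Hence $V(n)=V^\circ(n)=IH^*(M^G(r,n))$, graded symmetrically about zero.

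(ii) If $K$ is trivial and all semistable sheaves with $c_2=n$ are stable, then $V(n)=V^\circ(n)$ is the cohomology of $M^G(r,n)$.

(iii) Under (a), on any surface, $V^\circ(n)$ is the homology of the possibly singular space $M^G(r,n)$, by (A).

\section{An Uhlenbeck space for Higgs sheaves.}

Tajakka [Ta] realized the Uhlenbeck space as a moduli space of complexes. We do the same for Higgs sheaves. Let $\cA\subset D^b(X)$ consist of the complexes $P$ such that $H^0(P)$ is zero or a $\mu$-semistable Higgs sheaf of slope $\mu$, $H^1(P)$ has finite length, and the other cohomology sheaves vanish.

This is the extension closure of the locally free $\mu$-stable Higgs sheaves of slope $\mu$ and the objects $\Oo_p[-1]$, $p\in X$. These generators have no negative Ext groups, and every non-zero map between two of them is invertible. So $\cA$ is an abelian category of finite length, and they are its simple objects. An object $P$ of rank $r$ is a sheaf if and only if it has no non-zero quotient of rank zero. It is a Gieseker semistable sheaf if and only if
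\begin{equation}\label{king}
r\,\chi(P')\le\rk(P')\,\chi(P)\quad\mbox{for all subobjects }P'\subset P.
\end{equation}
Indeed, $\chi(P')\le\chi(H^0(P'))$, and (\ref{king}) for $P'=H^0(P)$ forces $H^1(P)=0$.

Let $\fA_n\supset\fN_n^\mu$ be the stack of objects of $\cA$ with the invariants $(r,c_1(L),n)$.

\begin{theorem}
The stack $\fA_n$ is of finite type with affine diagonal, and it is open in the stack of compactly supported complexes on $X$. It has a good moduli space $U_n$, an algebraic space whose points are the semisimple objects.
\end{theorem}
{\it Proof.} This is given in Section 7. $\Box$

\bigskip

We obtain maps $a:\fN_n^\mu\to U_n$ and $b:N_n\to U_n$. The determinant and the traces of the powers of $\Phi$ factor through $U_n$. Whether the sheaf underlying $H^0(P)$ is $\mu$-semistable depends only on the simple factors of $P$, so $\fN_n^{\mu,\circ}$ is the preimage of an open subspace $U_n^\circ$.

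The stack of complexes on $X$ is the $(-1)$-shifted cotangent stack of that on $S$ [BCS], [Ki1]. Thus $\fA_n$ is an oriented d-critical stack, and it has the usual local description (cf. [To], [BDIKP]).

Let $P=\bigoplus P_i^{\oplus m_i}$ be a point of $U_n$, with distinct simple $P_i$. Put $G=\prod GL(m_i)$ and $R=Ext^1_X(P,P)$. Then $R$ is a space of representations of a quiver, which is symmetric by (\ref{sym}) and Serre duality on $X$. Assign to a dimension vector $(d_i)$ the rank $\sum d_i\rk P_i$ and the Euler characteristic $\sum d_i\chi(P_i)$. Let $R^\mu$ be the set of representations with no non-zero quotient of rank zero, and $R^{ss}\subset R^\mu$ the set of those satisfying (\ref{king}).

\begin{prop}
(a) Over an \'etale neighbourhood of $P$ in $U_n$, the stack $\fA_n$ is $[Z/G]$, where $Z$ is the critical locus of an invariant function $W$ on $Y=R\times_{R\git G}T$, with $T$ affine and \'etale over $R\git G$. Here $\varphi=\phi_W\Q[\dim R-\dim G]$, and $\fN_n^\mu$, $\fN_n^{ss}$ are the preimages of $R^\mu$, $R^{ss}$.

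(b) The map $\sigma:U_n\times Sym^kX\to U_{n+k}$ induced by $(P,Q)\mapsto P\oplus Q[-1]$ is finite.
\end{prop}
{\it Proof.} (a) By [AHR] the stack is locally $[Z/G]$, with $Z$ affine and $P$ a fixed point. Embed $Z$ equivariantly in a smooth affine $Y$ with tangent space $R$ at $P$. By Luna's lemma $Y$ has the stated form after shrinking. Lift the d-critical structure to an invariant function $W$. Then $(Y,W)$ is a critical chart near $P$ by [Jo, Proposition 2.7]. Since $G$ is connected, the double cover comparing the orientations is trivial \'etale locally on $Z\git G$.

Consider the derived global sections of the universal object, and its derived fibre at a point of $S$. After shrinking, the classes of these perfect complexes on $[Z/G]$ are pulled back from $BG$. Filtrations of the object $z\in Z$ are given by cocharacters $\lambda$ for which $\lim_{t\to0}\lambda(t)z$ exists, and such a limit exists if and only if it exists in $R$. The graded pieces then have the same rank and $\chi$ as the weight spaces of $\lambda$ on $P$. No non-zero object has $\rk=\chi=0$. So the same pairs $(\rk,\chi)$ occur for subobjects of $z$ and for subrepresentations of its image in $R$. This identifies the two open substacks.

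(b) In the chart (a), $\sigma$ is a finite union of components of the maps $Z^\lambda\git G^\lambda\to Z\git G$. These are finite by Luna's theorem. $\Box$

\section{Stratifications and the lowest perverse piece.}

We use the following estimate twice. Let $h:\fZ\to T$ be a finite type map from a stack to an algebraic space. Suppose that $T$ is a finite union of constructible sets $T'$ with
\begin{equation}\label{small}
2\dim h^{-1}(y)+\dim T'\le d-\ell\qquad(y\in T').
\end{equation}
Then $h_*\D_\fZ[-d]\in\pD^{\ge\ell}$, since its costalk at $y$ in degree $j$ is $H^{BM}_{d-j}(h^{-1}(y))$.

Put $\cK_n=a_*\varphi$ and $\cB_n=\pH^1(\cK_n)$. The next result is a variant of Toda's invariance of BPS sheaves under wall-crossing [To].

\begin{prop}
One has $\cK_n\in\pD^{\ge1}$. Restriction to $\fN_n^{ss}$ induces an isomorphism $\cB_n\simeq b_*\BPS_n$, and $\cB_n[-1]\to\cK_n$ is a split monomorphism. Hence, up to a shift of degrees,
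$$V(n)=H^*_L(U_n,\cB_n)\subset H^*_L(\fN_n^\mu,\varphi),$$
and likewise for $V^\circ(n)$.
\end{prop}
{\it Proof.} All truncations are perverse. We claim that $a_*\varphi$ and $g_*\varphi$ lie in $\pD^{\ge1}$, that $b_*\tau_{\le1}g_*\varphi=\tau_{\le1}b_*g_*\varphi$, and that restriction identifies this complex with $\tau_{\le1}a_*\varphi$. The proposition follows, since $\tau_{\le1}g_*\varphi$ is a summand of $g_*\varphi$ by (C). The claim is local on $U_n$, so we use Proposition 2.2.

\medskip

{\it Step 1.} First consider the constant sheaf $\Q[d]$, $d=\dim R-\dim G$, and the maps
$$a:[R^\mu/G]\to R\git G,\qquad [R^{ss}/G]\stackrel{g}{\to}R^{ss}\git G\stackrel{b}{\to}R\git G.$$
Both $a$ and $g$ can be approximated by projective maps: the source carries vector bundles with open subsets which are projective over the target, and whose complements have arbitrarily large codimension in each fibre. For $g$ see [DM]. For $a$, take the space of representations together with $m\gg0$ vectors at each vertex of positive rank which generate the representation. Consequently, as in [DM], the decomposition theorem holds for these maps, and their direct images commute with vanishing cycles.

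For a symmetric quiver, $[R/G]\to R\git G$ satisfies (\ref{small}) over the strata of semisimple representations with $\ell$ simple summands, counted with multiplicity. The same is true of $g$ and stable summands. This is the virtual smallness of [MR]. Hence $a_*\Q[d]$, $g_*\Q[d]$ and $b_*g_*\Q[d]$ lie in $\pD^{\ge1}$. Moreover, the semisimple perverse sheaf $\mathcal I=\pH^1(b_*g_*\Q[d])$ has no summand supported outside the locus of simple representations.

The set $R^\mu\setminus R^{ss}$ contains no simple representation, so its contribution to the localization triangle lies in $\pD^{\ge2}$. Thus $\pH^1(a_*\Q[d])\to\mathcal I$ is injective. It is bijective over the simple locus, and therefore everywhere.

Next, $b_*\pH^1(g_*\Q[d])[-1]$ is a summand of $b_*g_*\Q[d]$. So $b_*\pH^1(g_*\Q[d])$ lies in $\pD^{\ge0}$, and it is perverse by the relative hard Lefschetz theorem. The complementary summand $b_*\tau_{\ge2}g_*\Q[d]$ contributes to $\mathcal I$ only outside the simple locus, hence not at all. This proves the claim for $\Q[d]$.

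\medskip

{\it Step 2.} Pull back to $T$ and apply $\phi_W$. This functor is t-exact and commutes with $a_*$, $g_*$ and $b_*$. The claim for $\varphi$ follows. $\Box$

\bigskip

Suppose now that $K\cdot H<0$. Let $M^U(r,n)\subset U_n$ be the closure of the locus of $\mu$-stable bundles with determinant $L$. By [Ta] it is the usual Uhlenbeck compactification up to a bijective morphism, which does not affect $IH^*$. Write $P_t$ for the shifted intersection Poincar\'e polynomial. For a partition $\lambda=(1^{m_1}2^{m_2}\ldots)$ put $Sym^\lambda S=\prod Sym^{m_i}S$.

\begin{theorem}
If $K\cdot H<0$, then
$$IH^*(M^G(r,n))\simeq\bigoplus_\lambda IH^*(M^U(r,n-|\lambda|))\otimes IH^*(Sym^\lambda S),$$
and therefore
$$\sum_nq^nP_t(M^G(r,n))=Z_S(q,t)\sum_nq^nP_t(M^U(r,n)).$$
\end{theorem}
{\it Proof.} By (C) and Proposition 3.1, $\cB_n$ is a semisimple perverse sheaf. Let $d=\dim\fN_n^\mu$. A point $y$ in the image of $a$ consists of $\mu$-stable bundles $E_1,\dots,E_\ell$ and a zero-cycle on $S$, supported at $m$ points, say. The points with the same numerical data form a set $T'$ with
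$$\dim T'\le\sum_j(1-\chi(E_j,E_j))+2m.$$

A sheaf in $a^{-1}(y)$ has, after reordering, a filtration with quotients $F_j\subset E_j$. Let $E_j/F_j$ have length $k_j$ and be supported at $m_j$ points, so that $\sum m_j\ge m$. The punctual Quot scheme of length $k$ in rank $r$ is irreducible of dimension $rk-1$ [Ba, Theorem 2.2], [EL]. All groups $Ext^2(F_i,F_j)$ vanish. So the stack of such filtered sheaves has dimension
$$\sum_j(k_j\rk E_j-m_j-1)-\sum_{i<j}\chi(F_j,F_i).$$
Now $d=-\sum_{i,j}\chi(F_i,F_j)$ and $\chi(F_j,F_j)=\chi(E_j,E_j)-2k_j\rk E_j$. By (\ref{sym}), twice the above dimension equals
$$d-\ell-\sum_j(1-\chi(E_j,E_j))-2\sum_jm_j\ \le\ d-\ell-\dim T'.$$
This is (\ref{small}). Hence no summand of $\cB_n$ is supported on the locus $\ell\ge2$.

Over the open locus $\ell=1$ we are in the situation of [Ba, Section 3]. The map $b$ is projective, with smooth source consisting of $\mu$-stable sheaves. Over the stratum where the zero-cycle has type $\lambda$, with $m$ parts, its fibres are irreducible of dimension $r|\lambda|-m$, which is half the codimension of the stratum. So there $\cB_n$ is the sum of the intersection complexes of the closures of these strata, each taken once. By the previous paragraph the same holds on all of $U_n$.

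Fix the determinant as in Example (i). By Proposition 2.2(b), the closure of the stratum of type $\lambda$ is a finite, generically one-to-one image of $M^U(r,n-|\lambda|)\times Sym^\lambda S$. This gives the first formula. The second follows from Macdonald's formula, as in [Ba, Theorem 3.7]. $\Box$

\medskip

{\bf Remark.} The series on the left is known for $\mathbb{P}^2$ in every rank [MM]. So the theorem determines the intersection Betti numbers of all the Uhlenbeck spaces $M^U(r,n)$ of $\mathbb{P}^2$.

\section{Correspondences and the main theorem.}

Choose $\mu_0\ge\mu$. Let $\fM_n$ be the derived stack of torsion-free sheaves with invariants $(r,c_1(L),n)$ all of whose subsheaves have slope at most $\mu_0$. It is quasi-smooth and of finite type, with virtual dimension $2rn+\mathrm{const}$. For $\mu_0=\mu$ we have $\widetilde\fM_n=\fN_n^{\mu,\circ}$. For $\mu_0\gg0$ we have $\widetilde\fM_n\supset\fN_n^\mu$ for all $n$. Put
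$$\mathbb{M}(n)=H^{BM}_L(\fM_n)\simeq H^*_L(\widetilde\fM_n,\psi).$$

Let $\fT_k$ be the derived stack of sheaves of length $k$ on $S$. Let $\fE$ be the derived stack of exact sequences $0\to F'\to F\to Q\to0$ with $F\in\fM_n$, $F'\in\fM_{n+k}$ and $Q\in\fT_k$. It gives two correspondences
$$\fT_k\times\fM_n\stackrel{q^+}{\longleftarrow}\fE\stackrel{p^+}{\longrightarrow}\fM_{n+k},\qquad
\fT_k\times\fM_{n+k}\stackrel{q^-}{\longleftarrow}\fE\stackrel{p^-}{\longrightarrow}\fM_n.$$
The maps $q^+$ and $q^-$ exhibit $\fE$ as an open substack of the total spaces of $RHom(F,Q)$ and $RHom(Q,F')[1]$. So $q^\pm$ is quasi-smooth of relative dimension $\pm rk$, and the maps $p^\pm$ are quasi-smooth too. The latter are proper, being Quot schemes of $\mathcal{E}xt^1(F',\Oo)$ and of $F$.

Using virtual pullback [Kh], set $A^\pm(w)=p^\pm_*(q^\pm)^!(w\boxtimes-)$ for $w\in H^{BM}(\fT_k)$. Let $w\star w'$ be the Hall product of zero-dimensional sheaves, with $w$ placed on the subsheaf. It preserves homological degree. By base change $A^+$ is a left action of this algebra on $\bigoplus\mathbb{M}(n)$, and $A^-$ is a right action [KV], [MMSV].

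\bigskip

Let $\fT_k^{pt}\subset\fT_k$ be the locus of sheaves supported at a single point. By the theorem on punctual Quot schemes quoted above, applied in rank $k$, it is irreducible of dimension $(k^2-1)-k^2+2=1$. Its homology is an $H^*(S)$-module through the support map.

Let $w$, $w'$ be even classes on $\fT_k^{pt}$, $\fT_l^{pt}$. Both $w\star w'$ and $w'\star w$ refine to classes on the stack of triples $(Q,x,y)$ with $Q$ of support cycle $kx+ly$. They agree where $x\ne y$. So their difference comes from a class $\{w,w'\}$ on $\fT_{k+l}^{pt}$ of degree $\deg w+\deg w'$, and in the Hall algebra
\begin{equation}\label{bracket}
[\alpha w,\beta w']=\alpha\beta\{w,w'\}\qquad(\alpha,\beta\in H^*(S)).
\end{equation}

Let $\theta_1$ be the fundamental class of $\fT_1^{pt}=S\times B\Gm$, and $u$ the first Chern class of the tautological line bundle. Following the recursion of Lehn [Le], put
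$$\theta_{k+1}=\tfrac1k\{u\theta_1,\theta_k\}\in H_2^{BM}(\fT_{k+1}^{pt}).$$
Each $\theta_k$ is a multiple of the fundamental class.

\medskip

{\bf Definition.} For $k>0$ and $\alpha\in H^*(S)$, put $P^\alpha_{-k}=A^+(\alpha\theta_k)$ and $P_k^\alpha=A^-(\alpha\theta_k)$.

\begin{theorem}
Let $S$, $r$ and $L$ be arbitrary, and let $H$ satisfy the Symmetry Condition. Then the operators $P_i^\alpha$ induce maps $V(n)\to V(n-i)$ and $V^\circ(n)\to V^\circ(n-i)$ of degree $\deg\alpha-2$. On both $\bigoplus_nV(n)$ and $\bigoplus_nV^\circ(n)$ their supercommutators are
$$[P_i^\alpha,P_j^\beta]=(-1)^{ri-1}\,ri\,\delta_{i+j,0}\,\langle\alpha,\beta\rangle\,Id.$$
\end{theorem}

\begin{corr}
Each of these two spaces is the tensor product of the Fock module with its space of vacuum vectors. In particular its Poincar\'e series is $Z_S(q,t)$ times a series with non-negative coefficients. If $K\cdot H<0$, the oscillator algebra acts on $\bigoplus_nIH^*(M^G(r,n))$ with vacuum space $\bigoplus_nIH^*(M^U(r,n))$.
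\end{corr}

{\bf Remark.} Under (a) and (b), the virtual pullback of $[\fT_k^{pt}]$ is the class of Baranovsky's correspondence, because $q^+$ is smooth where $F$ is locally free and the remaining locus has smaller dimension. Comparing constants shows that $P^\alpha_{\pm k}$ are then his operators, up to a common sign depending on $k$.

\bigskip

Before the proof we show that some condition on $H$ is needed.

\begin{theorem}
Let $S=C\times\mathbb{P}^1$ with $C$ an elliptic curve, and let $s$, $f$ be the classes of $C\times pt$ and $pt\times\mathbb{P}^1$. Take $H=s+3f$ and $c_1(L)=-s+3f$, so that $K\cdot H=-6$. Then $\bigoplus_nIH^*(M^G(2,n))$ has no action of the oscillator algebra in which $p_i^\alpha$ lowers $n$ by $i$. The same holds if the components without stable sheaves are included in $M^G$.
\end{theorem}
{\it Proof.} Consider $H_t=s+tf$ for $t\ge3$, and $n\le2$. We use the description of wall-crossing in rank two from [EG], [MW]. For $t\gg0$ the moduli spaces are empty, since $c_1(L)\cdot f$ is odd [HL, 5.3].

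A wall comes from a pair $F_i=L_i\otimes I_{Z_i}$, $i=1,2$, with $L_1\otimes L_2\simeq L$. Here $c_1(L_1)-c_1(L_2)=js-mf$ with $j,m$ odd and positive, $t=m/j$, and $n=(jm-3)/2+n_1+n_2$, where $n_i$ is the length of $Z_i$. Thus $j=1$ and $m\in\{3,5,7\}$. Since $K=-2s$, Riemann--Roch gives
$$\dim Ext^1(F_2,F_1)=2m+n_1+n_2,\qquad\dim Ext^1(F_1,F_2)=n_1+n_2.$$
As $t$ decreases through $m$, the projective bundle of extensions of the second kind over $C\times S^{[n_1]}\times S^{[n_2]}$ is replaced by that of the first kind. All the spaces involved are smooth and projective. By additivity of the weight polynomial, the sum of the Betti numbers increases by $2m\cdot4\,z_{n_1}z_{n_2}$, where $z_0,z_1,z_2=1,8,40$ are the first coefficients of $Z_S(q,1)$.

For $m=3$ one has $\chi(L_1)=\chi(L_2)$. So for Gieseker stability at $t=3$ the replacement takes place when $n_1>n_2$, and $n_1=n_2$ gives strictly semistable sheaves. Write $d_n=\dim IH^*(M^G(2,n))$. Then $d_n=0$ for $n<0$. The moduli space for $n=0$ is a copy of $C$ without stable points, so $d_0$ is $0$ or $4$, according to the convention. For $n=1$ the space is smooth and
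$$d_1=10\cdot4+6\cdot4\cdot8=232.$$
For $n=2$, make all the replacements for $m=7,5$, and only the one with $(n_1,n_2)=(2,0)$ for $m=3$. The result is a smooth projective moduli space of twisted stable sheaves which maps onto $M^G(2,2)$. By the decomposition theorem,
$$d_2\le14\cdot4+2\cdot10\cdot4\cdot8+6\cdot4\cdot40=1656.$$

An action would make our space a sum of Fock modules, with $d_0$ vacuum vectors for $n=0$ and $232-8d_0$ for $n=1$. Then $d_2\ge40d_0+8(232-8d_0)\ge1760$, a contradiction. $\Box$

\bigskip

{\it Beginning of the proof of Theorem 4.1.} We need three propositions. The first two are proved in Section 5 and the third in Section 6.

Let $\fL$ be the stack of exact sequences $0\to F'\to F\to Q\to0$ of sheaves on $X$, where $F\in\widetilde\fM_n$, $F'\in\widetilde\fM_{n+k}$, and $Q$ lies over a single point of $S$. Let $\Pi:\fL\to S$ record that point. Let $s$ and $t$ be the projections of $\fL$ to the source and target of the operator considered. Thus $(s,t)=(F,F')$ for $P_{-k}$ and $(s,t)=(F',F)$ for $P_k$.

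\begin{prop}
In both cases $t$ is proper, and there is a morphism $\nu:s^*\varphi[2]\to t^!\varphi$ such that $P^\alpha_{\pm k}(v)=t_*\nu(\Pi^*\alpha\cdot s^*v)$.
\end{prop}

\begin{prop}
For $\mu_0\gg0$, the restriction $\mathbb{M}(n)\to H_L^*(\fN_n^\mu,\psi)$ is surjective.
\end{prop}

Let $F$ be the universal sheaf, $C(z)=\sum_i(-1)^ic_i(F)z^{r-i}$ and $\kappa=c_1(K)$. Dividing formally by $\kappa$, define $h_m\in H^{2m}(\fM_n\times S)$ by
$$\sum_{m\ge0}h_mz^{-m-1}=\frac1\kappa\Big(\frac{C(z+\kappa)}{C(z)}-1\Big).$$
In particular
$$h_0=r,\qquad h_1=c_1+\tbinom r2\kappa,\qquad h_2=c_1^2-2c_2+(r-1)\kappa c_1+\tbinom r3\kappa^2.$$

\begin{prop}
On $\mathbb{M}(n)$, the commutator $[A^-(\alpha u^j\theta_1),A^+(\beta u^i\theta_1)]$ is the cap product with $(-1)^{r-1}\int_S\alpha\beta\,h_{i+j}$.
\end{prop}

{\it End of the proof of Theorem 4.1.}

\medskip

{\it Step 1. The relations hold on $\bigoplus\mathbb{M}(n)$.} The class $\{\theta_k,\theta_l\}$ has degree $4$ on a stack of dimension $1$, so it is zero. By (\ref{bracket}), operators with indices of the same sign supercommute.

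For $k>0$ put $x_{-k}=P_{-k}^\beta$ and $x_k=(-1)^{rk-1}P_k^\alpha$. Put $e=A^+(u\theta_1)$ and $f=(-1)^rA^-(u\theta_1)$. The definition of $\theta_{k+1}$ gives
$$[e,x_{-k}]=kx_{-k-1},\qquad[f,x_k]=-kx_{k+1}.$$
By Proposition 4.6, $[x_1,x_{-1}]=r\langle\alpha,\beta\rangle$, and $[f,e]=2n+\mathrm{const}$ on $\mathbb{M}(n)$. Also $[f,x_{-1}]$ and $[e,x_1]$ are K\"unneth components of $\pm h_1$. These supercommute with all our operators, since $c_1(F)=c_1(F')$ on $\fE\times S$. By the Jacobi identity and induction,
$$[f,x_{-k}]=kx_{-k+1},\qquad[e,x_k]=-kx_{k-1}\qquad(k\ge2).$$
Put $D_{k,l}=[x_k,x_{-l}]$, and $D_{0,l}=D_{k,0}=0$. If $D_{k,l}$ is a scalar, it commutes with $e$ and $f$, and so
$$lD_{k,l+1}=kD_{k-1,l},\qquad kD_{k+1,l}=lD_{k,l-1}.$$
Induction on $k+l$ gives $D_{k,l}=rk\,\delta_{k,l}\langle\alpha,\beta\rangle$, as required.

\medskip

{\it Step 2. The operators descend to $H_L^*(\fN_n^\mu,\varphi)$.} At a point of $\fL$, $F$ is $\mu$-semistable if and only if $F'$ is. So $\nu$ restricts to the semistable loci and defines operators there, compatible with restriction. By Proposition 4.5 they satisfy the relations and are independent of the choices made. For $V^\circ$ we take $\mu_0=\mu$ and skip this step.

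\medskip

{\it Step 3. They preserve $V$ and $V^\circ$.} The characteristic polynomial of $\Phi$ defines a spectral surface in $U_n\times X$, finite over $U_n\times S$. Let $\Sigma\subset U_n\times Sym^kX$ consist of the cycles which lie on the spectral surface and over a single point of $S$. Then $\Sigma$ is finite over $U_n\times S$. So $\Sigma\to U_n$ is proper with fibres of dimension at most $2$, while $\sigma:\Sigma\to U_{n+k}$ is finite.

Since $F'$ is an extension of $F$ by $Q[-1]$ in $\cA$, the semistable part of $\fL$ maps to $\Sigma$ compatibly with both projections. Write $\bar s,\bar t$ for the maps from $\Sigma$ lying under $s,t$. The direct image of $\nu$ gives a morphism
$$\bar t_*\bar s^*\cK[2]\longrightarrow\cK.$$
The operator $P^\alpha_{\pm k}$ is pullback to $\Sigma$, followed by multiplication by $\alpha$ and by this morphism. The map $\bar t$ is proper, and the fibre dimensions of $\bar s$ and $\bar t$ add up to at most $2$. Hence the functor $\bar t_*\bar s^*[2]$ is right t-exact. So the morphism restricts to
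\begin{equation}\label{low}
\bar t_*\bar s^*\cB[2]\longrightarrow\cB.
\end{equation}
By Proposition 3.1 the operators preserve $\bigoplus V(n)$, and they have the stated degree. The same argument over $U_n^\circ$ applies to $V^\circ$. $\Box$

\bigskip

{\it Proof of Corollary 4.2.} Since $V(n)=V^\circ(n)=0$ for $n\ll0$, the first assertion is the algebraic Stone--von Neumann theorem.

Let $K\cdot H<0$, and let $IC\subset\cB_n$ be the summand belonging to the empty partition in the proof of Theorem 3.2. For an annihilation operator, $\bar s$ is finite and its image contains no vector bundle. So $\bar s^*IC\in\pD^{\le-1}$, and (\ref{low}) vanishes on $\bar t_*\bar s^*IC[2]$. Thus $IH^*(M^U(r,n))$ consists of vacuum vectors. By the character formula of Theorem 3.2 there are no others. $\Box$

\section{Passing from sheaves to Higgs sheaves.}

Khan and Kinjo [KK] lift virtual pullbacks to $(-1)$-shifted cotangent stacks by microlocal methods. We give a direct proof of what we need. It combines the use of Jouanolou's device in [Ki2] with a computation similar to Davison's in the appendix to [RS].

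Let $f:\fC\to\fB$ be a quasi-smooth map, of relative dimension $d$, between quasi-smooth stacks of finite type. Assume that each stack is affine over the quotient of a quasi-projective scheme by a linearized action of a linear algebraic group. The stacks of Section 4 have this property, by Grothendieck's embedding of Quot schemes. Put $T_f=\fC\times_\fB\widetilde\fB$. It has a projection $f_1$ to $\widetilde\fB$ and a closed embedding $f_2$ in $\widetilde\fC$.

\begin{lemma}
There are morphisms $f_1^*\psi_\fB[2d]\to f_2^!\psi_\fC$ and $f_2^*\psi_\fC\to f_1^!\psi_\fB$ on $T_f$ such that, under (A), the composites
$$f^*\pi_*\psi_\fB[2d]\to\pi_*f_1^*\psi_\fB[2d]\to\pi_*\psi_\fC,\qquad
\pi_*\psi_\fC\to\pi_*f_1^!\psi_\fB=f^!\pi_*\psi_\fB$$
are the Gysin map $f^*\D_\fB[2d]\to\D_\fC$ and the identity of $\D_\fC$.
\end{lemma}
{\it Proof.} The automorphisms of $\D$ are locally constant functions, and we may rescale our morphisms by such functions. So the choice of the isomorphisms $\pi_*\psi\simeq\D$ is irrelevant, and so are signs.

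\medskip

{\it Step 1.} The Borel construction followed by Jouanolou's device gives smooth maps $B\to\fB$ and $C\to\fC\times_\fB B$ from affine derived schemes. They are locally trivial, with fibres acyclic up to any prescribed degree. All the complexes in the statement are bounded and constructible. So if that degree is large, pullback along $C\to\fC$ is bijective on the Hom groups in which our morphisms and identities lie. Both $\psi$ and the Gysin map are compatible with smooth pullback. We may therefore replace $f$ by $C\to B$.

\medskip

{\it Step 2.} A quasi-smooth map $C\to B$ of affine derived schemes identifies $C$ with the zero locus of a section of a vector bundle $N$ on an open subset of $B\times M$, where $M$ is smooth and affine and $N$ comes from $M$. To see this, embed $C$ in $B\times\mathbb A^m$. Its conormal bundle is classified by a map to a variety of idempotent matrices. Let $M$ be the product of that variety with $\mathbb A^m$. The conormal bundle of $C$ in $B\times M$ is then pulled back from $M$, and it lifts to generators of the ideal of $C$ near $C$.

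Apply this also to $B\to pt$. The lemma is clear for smooth maps. So we may assume that $B$ is the zero locus of a section $s$ of $E$ on a smooth variety $Y$, and that $C$ is the zero locus of a section $(s,t)$ of $E\oplus N$, with $\rk N=-d$.

\medskip

{\it Step 3.} On $E^\vee\oplus N^\vee$ put $W=\langle s,\xi\rangle+\langle t,\eta\rangle$, and let $i$ be the inclusion of $\{\eta=0\}$. Apply $\phi_W$ to the Gysin and restriction maps
$$i_*i^*\pi^*\D_Y[2d]\to\pi^*\D_Y,\qquad\pi^*\D_Y\to i_*i^*\pi^*\D_Y.$$
We get $\psi_B[2d]\to\psi_C$ and $\psi_C\to\psi_B$. Since $\widetilde B\cap\widetilde C=T_f$, adjunction turns these into morphisms of the required form.

By the description in (A), the second induces the natural map $\Gamma_C\D_Y\to\Gamma_B\D_Y$, as required. The first induces a map $\D_B[2d]\to\pi_*\psi_C$, which we must compare with the Gysin map. Both are given by multiplication by a cohomology class of $(E^\vee\oplus N^\vee)|_B$ with supports in $\{\re\langle t,\eta\rangle\le0\}$. For our map it is the pullback by $\eta$ of the Thom class of $N^\vee$. For the Gysin map it is the pullback by $t$ of the Thom class of $N$.

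Both classes come from $N\oplus N^\vee$. There the open set $\{\re\langle v,\eta\rangle>0\}$ projects to $N\setminus0$ and to $N^\vee\setminus0$ with half-spaces as fibres. So the two classes are Thom classes of the same spherical fibration, and they agree up to sign. $\Box$

\bigskip

{\it Proof of Proposition 4.4.} Write $p,q$ for $p^\pm,q^\pm$. Use the first morphism of the lemma for $q$ and the second for $p$. On $\widetilde\fE$ we obtain
$$q_{2*}q_1^*(\psi_\fT\boxtimes\psi_\fM)[\pm2rk]\to\psi_\fE\to p_{2*}p_1^!\psi_\fM,$$
and this induces $p_*q^!$ on cohomology. By adjunction the composite is a morphism on $T_q\cap T_p$, from the $*$-pullback of $(\psi_\fT\boxtimes\psi_\fM)[\pm2rk]$ to the $!$-pullback of $\psi_\fM$. The intersection is closed in $T_p$, hence proper over the target.

The obstruction space of $\fE$ is the filtration-preserving $Ext^2(F,F)$. Its dual is $H^0$ of the cone of $RHom(Q,F'\otimes K)\to RHom(F,F\otimes K)$. A Higgs field on $F$ and a pair of Higgs fields on $F'$ and $Q$ have the same image in this group if and only if the former preserves $F'$ and induces the latter. So, up to the sign of the Higgs field of $Q$, $T_q\cap T_p$ is the stack of exact sequences on $X$.

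By (A), $\theta_k$ is a morphism from the constant sheaf on $\pi^{-1}(\fT_k^{pt})$, shifted by $2$, to $\psi_\fT$. Composing with it gives $s^*\psi[2\pm2rk]\to t^!\psi$ on $\fL$. The virtual dimensions of target and source differ by $\pm2rk$. So this is a morphism $s^*\varphi[2]\to t^!\varphi$. $\Box$

\bigskip

{\it Proof of Proposition 4.5.} We adapt the argument of Atiyah and Bott [AB]. Let $\fU$ be the stack of Higgs sheaves with our invariants whose invariant subsheaves have slope at most $\mu_0$. It is of finite type and contains $\widetilde\fM_n$. So it suffices to show that restriction from $\fU$ to $\fN_n^\mu$ is surjective.

Define the type of a Higgs sheaf to be the list of Hilbert polynomials of the terms $F_1\subset F_2\subset\cdots$ of its slope Harder--Narasimhan filtration. We remove the finitely many unstable types one at a time, and keep writing $\fU$ for what remains.

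Choose a type whose polygon is maximal in $\fU$ and, subject to this, for which $\sum\chi(F_i)$ is maximal. In an object of $\fU$, any flag of invariant subsheaves with these Hilbert polynomials is the Harder--Narasimhan filtration. Indeed, the first condition shows this for the saturated flag, and the second shows that the flag is already saturated. Hence the stack $\fS$ of such flags, which is proper over $\fU$, is homeomorphic to a closed stratum. It is open and closed in $Filt(\fU)$, and it is the preimage of an open and closed $\fZ\subset Grad(\fU)$. Therefore
$$H^*_{\fS,L}(\fU,\varphi)=H^*_L(\fZ,gr_*ev^!\varphi).$$
By (B) the coefficients on the right are shifted perverse sheaves, so they descend to the rigidification $\bar\fZ$ of $\fZ$ by the grading $\Gm$. By the Leray--Hirsch theorem, this group is the space of polynomials in a class $z$ of degree $2$ with coefficients in the corresponding group for $\bar\fZ$. A homogeneous class in $H^*(\fZ)$ which is non-zero on $B\Gm$ has invertible leading coefficient in $z$, and so acts injectively.

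The bundles $H^0(F(jH))$, for three large values of $j$, define a map $\fU\to BG$, where $G$ is a product of three general linear groups. The grading on $\fZ$ gives a cocharacter $\lambda$ of $G$. No object of $\fU\setminus\fS$ has an endomorphism conjugate to $d\lambda$, since its eigensheaves would give a flag as above. The semisimple endomorphisms of these objects fill out the conjugates of finitely many linear subspaces of a Cartan subalgebra. So some homogeneous invariant polynomial $\epsilon\in H^*(BG)$ vanishes on all of them, but not at $d\lambda$.

By the localization theorem of equivariant cohomology, a power of $\epsilon$ vanishes in $H^*(\fU\setminus\fS)$. But $\epsilon$ acts injectively on $H^*_{\fS,L}(\fU,\varphi)$. So the connecting map from $H^*_L(\fU\setminus\fS,\varphi)$ to this group is zero, and restriction to $\fU\setminus\fS$ is surjective. $\Box$

\section{Computation of the commutator.}

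We now prove Proposition 4.6. The method, localizing to the diagonal and then taking residues, is that of Negu\c t [Ne1]. An additional argument is needed because the diagonal of a stack is not a closed embedding.

Write $\fM=\fM_n$. By base change, the two products are given by the derived stacks
$$\fZ_-=\{F\supset F_-\subset F'\},\qquad\fZ_+=\{F\subset F_+\supset F'\},$$
with source $F$ and target $F'$. In both, the step which decreases the sheaf has quotient $\Oo_x\otimes\ell_1$, and the other step has quotient $\Oo_y\otimes\ell_2$, where $\ell_1,\ell_2$ are lines. Put $u=c_1(\ell_1)$ and $v=c_1(\ell_2)$.

For a map $h:\fZ\to\fM$, consider the bivariant group $H(\fZ/\fM)=H^*(\fZ,h^!\Q)$. The two products are the operators defined by the classes $u^iv^j[\fZ_\pm/\fM]$, where $[\fZ_\pm/\fM]$ is the virtual class relative to the source, together with the factor $\alpha(y)\beta(x)$.

\medskip

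{\it Step 1.} Pushout and pullback of complexes are mutually inverse operations. So the open substacks of $\fZ_-$ and $\fZ_+$ on which $F\ne F'$ inside the common double dual are isomorphic as derived stacks. The isomorphism respects $F,F',x,y,\ell_1,\ell_2$.

Let $\fW$ be the stack of tuples $(F,F',x,y,\iota)$, where $\iota:I_x\otimes F\to F'$ is generically an isomorphism on each fibre. Since the first Chern classes agree, $\iota$ is an isomorphism outside a set finite over the base. The projections of $\fW$ to $\fM\times S^2$ given by $F$ and by $F'$ are representable. They are also separated. Indeed, a flat family of torsion-free sheaves over a discrete valuation ring has depth at least $2$ at closed points, so isomorphisms between such families extend across finitely many closed points.

The natural maps $\fZ_\pm\to\fW$ are therefore proper, and the diagonal $\fM\times S\subset\fW$ is closed. Replace $\fW$ by the union of the diagonal and the two images. It is then proper over both source and target.

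The direct images of our two classes in $H(\fW/\fM)$ agree off the diagonal. By the localization sequence, their difference comes from a class
$$\gamma\in H(\fM\times S/\fM)=H^*(\fM\times S).$$
So the commutator is the cap product with $\int_S\alpha\beta\gamma$. Let $\Delta$ be the diagonal of $S^2$. The map $\Delta_*$ is injective, so we can compute $\gamma$ by pushing both classes forward to $\fM\times S^2$ along the source map.

\medskip

{\it Step 2.} The decreasing step is the derived space of non-zero vectors in $F_x^\vee\otimes\ell_1$. The increasing step is that of non-zero vectors in $F_y\otimes K_y^{-1}\otimes\ell_2^{-1}[-1]$. Here the fibres are derived, and both complexes have amplitude $[0,1]$. By the projective bundle formula, the two integrals along the fibres are
$$u^i\mapsto[u^{-1}]\frac{u^i}{C_x(u)},\qquad v^j\mapsto(-1)^{r-1}[v^{-1}]\,v^jC_y(v+\kappa_y),$$
where $[u^{-1}]$ extracts a coefficient of the expansion at infinity.

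The second step is applied to the modified sheaf, whose class is $F-\Oo_x\otimes\ell_1$ or $F+\Oo_y\otimes\ell_2$. By Riemann--Roch, the series $C(z)$ of the sheaf $\Oo_\Delta$ has inverse $1+[\Delta]/(z(z-\kappa))$. Hence both direct images are given by the expression
$$(-1)^{r-1}[u^{-1}v^{-1}]\ u^iv^j\,\frac{C_y(v+\kappa_y)}{C_x(u)}\Big(1+\frac{[\Delta]}{(v-u)(v-u+\kappa)}\Big).$$
It is expanded in $|v|\gg|u|$ for $\fZ_-$, and in $|u|\gg|v|$ for $\fZ_+$. The difference is the sum of the residues at $v=u$ and $v=u-\kappa$. So
$$\gamma=(-1)^{r-1}[u^{-1}]\ \frac{u^i}{\kappa}\Big(u^j\,\frac{C(u+\kappa)}{C(u)}-(u-\kappa)^j\Big)=(-1)^{r-1}h_{i+j}.\qquad\Box$$

\section{Appendix: existence of the Uhlenbeck space.}

This appendix contains the proof of Theorem 2.1.

A perfect complex on $S$ has torsion-free $H^0$, finite length $H^1$ and no other cohomology if and only if it has Tor-amplitude $[-1,1]$ and is a vector bundle outside a finite set. This is an open condition. Semistability of $H^0$ is a constructible condition by generic flatness. It is stable under generization: for a family $P$ over a discrete valuation ring, $H^0(P)$ is flat, and its special fibre has finite colength in $H^0$ of the special fibre of $P$.

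So $\fA_n$ is open in Lieblich's algebraic stack of complexes [Li] on a compactification of $X$. Its diagonal is affine, since there are no negative Ext groups in $\cA$. It is of finite type, because semistable Higgs sheaves with fixed invariants are bounded, $c_2(H^0)+\mathrm{length}(H^1)=n$, and $c_2(H^0)$ is bounded below.

Maps $[\mathbb{A}^1/\Gm]\to\fA_n$ are filtrations in $\cA$. Hence closed points are semisimple objects and have reductive stabilizers. All stabilizers are unit groups of algebras, so they are connected, and $\fA_n$ has unpunctured inertia. By [AHLH, Theorem 4.1], a stack with these properties has a good moduli space if it is $\Theta$-reductive. Semisimple objects are then closed points by the Hilbert--Mumford criterion.

$\Theta$-reductivity means that a filtration of the generic fibre of a family over a discrete valuation ring extends to the family. By induction on the length of the filtration, it follows from the next lemma.

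\begin{lemma}
Let $P$ be a family of objects of $\cA$ over a discrete valuation ring, with generic fibre $P_\eta$ and special fibre $\bar P$. Every subobject $Q_\eta\subset P_\eta$ extends to a map of families $Q\to P$ whose special fibre is a monomorphism in $\cA$.
\end{lemma}
{\it Proof.} Let $\varpi$ be a uniformizer and $i$ the inclusion of the special fibre. The object $Q_\eta$ is an iterated extension of Gieseker semistable sheaves and shifted sheaves of finite length, all supported in the support of $P_\eta$. Each of these extends to a family by Langton's theorem [HL, 2.B.1]. The extension classes, and the map to $P$, extend after multiplication by powers of $\varpi$. So we obtain some map of families $f_0:Q_0\to P$ with generic image $Q_\eta$.

Given $f_j:Q_j\to P$, let $J_j$ be the kernel of $\bar f_j$ in $\cA$. Let $Q_{j+1}$ be the fibre of $Q_j\to i_*(\bar Q_j/J_j)$. Its special fibre is an extension of $J_j$ by $\bar Q_j/J_j$, so it is again a family. The restriction of $f_j$ to it has the form $\varpi f_{j+1}$. Multiplication by $\varpi$ gives a map $Q_j\to Q_{j+1}$ over $P$ with cone $i_*J_j$. We must show that $J_j=0$ for large $j$.

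At the generic point of the special fibre of $S$, the $Q_j$ form an increasing chain of submodules of $P$. So for large $j$ the rank of $J_j$ is zero, that is, $J_j=T_j[-1]$ with $T_j$ of finite length. Let $C_j$ be the cone of $f_j$. Its special fibre then has cohomology only in degrees $0$ and $1$. Hence $H^0(C_j)$ has no $\varpi$-torsion, and since its generic fibre is torsion-free, it is torsion-free. The triangle $i_*J_j\to C_j\to C_{j+1}$ gives an exact sequence
$$0\to H^0(C_j)\to H^0(C_{j+1})\to T_j\to H^1(C_j)\to H^1(C_{j+1})\to0.$$
The sheaves $H^0(C_j)$ increase inside their common double dual, and the sheaves $H^1(C_j)$ form a chain of quotients. Both chains stabilize. Therefore $T_j=0$ for large $j$. $\Box$

\begin{thebibliography}{DHKSV}
\small

\bibitem[AB]{AB} M. Atiyah, R. Bott, The Yang--Mills equations over Riemann surfaces, Phil. Trans. R. Soc. A 308 (1983).

\bibitem[AHLH]{AHLH} J. Alper, D. Halpern-Leistner, J. Heinloth, Existence of moduli spaces for algebraic stacks, Invent. Math. 234 (2023).

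\bibitem[AHR]{AHR} J. Alper, J. Hall, D. Rydh, A Luna \'etale slice theorem for algebraic stacks, Ann. of Math. 191 (2020).

\bibitem[Ba]{Ba} V. Baranovsky, Moduli of sheaves on surfaces and action of the oscillator algebra, J. Differential Geom. 55 (2000).

\bibitem[BBBJ]{BBBJ} O. Ben-Bassat, C. Brav, V. Bussi, D. Joyce, A `Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications, Geom. Topol. 19 (2015).

\bibitem[BCS]{BCS} T. Bozec, D. Calaque, S. Scherotzke, Relative critical loci and quiver moduli, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem[BDIKP]{BDIKP} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo, T. P\u adurariu, Cohomology of symmetric stacks, arXiv:2502.04253.

\bibitem[DHKSV]{DHKSV} B. Davison, L. Hennecart, T. Kinjo, O. Schiffmann, E. Vasserot, Hecke operators on symplectic surfaces and $\chi$-independence, arXiv:2607.01355.

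\bibitem[DM]{DM} B. Davison, S. Meinhardt, Cohomological Donaldson--Thomas theory of a quiver with potential and quantum enveloping algebras, Invent. Math. 221 (2020).

\bibitem[EG]{EG} G. Ellingsrud, L. G\"ottsche, Variation of moduli spaces and Donaldson invariants under change of polarization, J. Reine Angew. Math. 467 (1995).

\bibitem[EL]{EL} G. Ellingsrud, M. Lehn, Irreducibility of the punctual quotient scheme of a surface, Ark. Mat. 37 (1999).

\bibitem[G\"o]{Go} L. G\"ottsche, The Betti numbers of the Hilbert scheme of points on a smooth projective surface, Math. Ann. 286 (1990).

\bibitem[Gr]{Gr} I. Grojnowski, Instantons and affine algebras I, Math. Res. Lett. 3 (1996).

\bibitem[HL]{HL} D. Huybrechts, M. Lehn, The geometry of moduli spaces of sheaves, 2nd ed., Cambridge, 2010.

\bibitem[Jo]{Jo} D. Joyce, A classical model for derived critical loci, J. Differential Geom. 101 (2015).

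\bibitem[Kh]{Kh} A. Khan, Virtual fundamental classes of derived stacks I, arXiv:1909.01332.

\bibitem[Ki1]{Ki1} T. Kinjo, Dimensional reduction in cohomological Donaldson--Thomas theory, Compos. Math. 158 (2022).

\bibitem[Ki2]{Ki2} T. Kinjo, Virtual classes via vanishing cycles, Geom. Topol. 29 (2025).

\bibitem[KK]{KK} A. Khan, T. Kinjo, 3d cohomological Hall algebras for local surfaces, preprint.

\bibitem[KPS]{KPS} T. Kinjo, H. Park, P. Safronov, Cohomological Hall algebras for 3-Calabi--Yau categories, arXiv:2406.12838.

\bibitem[KV]{KV} M. Kapranov, E. Vasserot, The cohomological Hall algebra of a surface and factorization cohomology, J. Eur. Math. Soc. 25 (2023).

\bibitem[Le]{Le} M. Lehn, Chern classes of tautological sheaves on Hilbert schemes of points on surfaces, Invent. Math. 136 (1999).

\bibitem[Li]{Li} M. Lieblich, Moduli of complexes on a proper morphism, J. Algebraic Geom. 15 (2006).

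\bibitem[MM]{MM} J. Manschot, S. Mozgovoy, Intersection cohomology of moduli spaces of sheaves on surfaces, Selecta Math. 24 (2018).

\bibitem[MMSV]{MMSV} A. Mellit, A. Minets, O. Schiffmann, E. Vasserot, Coherent sheaves on surfaces, COHAs and deformed $W_{1+\infty}$-algebras, arXiv:2311.13415.

\bibitem[MR]{MR} S. Meinhardt, M. Reineke, Donaldson--Thomas invariants versus intersection cohomology of quiver moduli, J. Reine Angew. Math. 754 (2019).

\bibitem[MW]{MW} K. Matsuki, R. Wentworth, Mumford--Thaddeus principle on the moduli space of vector bundles on an algebraic surface, Internat. J. Math. 8 (1997).

\bibitem[Na]{Na} H. Nakajima, Heisenberg algebra and Hilbert schemes of points on projective surfaces, Ann. of Math. 145 (1997).

\bibitem[Ne1]{Ne1} A. Negu\c t, Shuffle algebras associated to surfaces, Selecta Math. 25 (2019).

\bibitem[Ne2]{Ne2} A. Negu\c t, $W$-algebras associated to surfaces, arXiv:1710.03217.

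\bibitem[Ne3]{Ne3} A. Negu\c t, Hecke correspondences for smooth moduli spaces of sheaves, arXiv:1804.03645.

\bibitem[Pf]{Pf} C. Pfammatter, An action of the affine Yangian $Y_{t_1,t_2}(\widehat{\mathfrak{gl}}_1)$ on the cohomology of the moduli space of stable sheaves on surfaces, arXiv:2608.27473.

\bibitem[RS]{RS} J. Ren, Y. Soibelman, Cohomological Hall algebras, semicanonical bases and Donaldson--Thomas invariants for 2-dimensional Calabi--Yau categories (with an appendix by B. Davison), arXiv:1508.06068.

\bibitem[Ta]{Ta} T. Tajakka, Uhlenbeck compactification as a Bridgeland moduli space, arXiv:2007.12237.

\bibitem[To]{To} Y. Toda, Gopakumar--Vafa invariants and wall-crossing, J. Differential Geom. 123 (2023).

\bibitem[TT]{TT} Y. Tanaka, R. Thomas, Vafa--Witten invariants for projective surfaces II: semistable case, Pure Appl. Math. Q. 13 (2017).

\bibitem[VW]{VW} C. Vafa, E. Witten, A strong coupling test of $S$-duality, Nuclear Phys. B 431 (1994).

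\end{thebibliography}

\end{document}
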